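# RANDOM EDGE FLIPS REACH THE UNIFORM INFINITE QUADRANGULATION IN LINEAR TIME

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a linear number of random edge flips brings any planar quadrangulation locally close to the uniform infinite quadrangulation. The error is a negative power of the number of flips per edge. In particular, the square lattice converges under flips to the uniform infinite quadrangulation.

**AMS classification:** 60C05, 60J27, 60K35, 05C80.

## 1 Introduction

Uniform planar maps are the standard discrete model of two-dimensional quantum gravity. Their encoding by labelled trees, due to Cori and Vauquelin and to Schaeffer [Sch], led to the convergence of large quadrangulations to the Brownian map (Le Gall [LG], Miermont [Mi2]). Their local structure is described by infinite maps, the first of which was built by Angel and Schramm [AS]. For quadrangulations, Chassaing and Durhuus [CD] and Krikun [Kr] gave two constructions, and Ménard [Me] proved that they define the same object. It is called the uniform infinite planar quadrangulation, or UIPQ.

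Physicists have simulated these surfaces since the 1980s by flipping edges at random (see [KKM, JKP]), and one would like to know how long this takes to produce the right geometry. Budzinski [B1] proved that mixing a triangulation of size $n$ requires at least order $n^{5/4}$ flips. Caraceni and Stauffer [CS] showed that the relaxation time for quadrangulations lies between $n^{5/4}$ and $n^{11/2}$, up to constants, and Caraceni [Ca] treated general maps. The upper bounds need a number of flips per edge that diverges with $n$. They say nothing about the dynamics in infinite volume, and they do not exclude long-lived phases, flat or branched, whose local geometry differs from that of the UIPQ.

Our main result, Theorem 4, shows that there is no such phase. Start from an arbitrary quadrangulation with $n$ faces and flip each edge at rate one. At time $t$, the ball of radius $r$ around a uniform edge is within total variation distance $Cr\min(t,n)^{-c}$ of the ball of the UIPQ, where $C$ and $c$ are universal. Local equilibrium therefore takes a linear number of flips, which is the optimal order. The same estimate holds in infinite volume and constructs the UIPQ as the limit of $\mathbb Z^2$ under flips. Both facts follow from a logarithmic Sobolev inequality with a defect, whose constants do not depend on $n$ (Theorem 5). We do not determine the best exponent $c$, nor the mixing time of the whole map.

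Several ideas are borrowed. The use of entropy production to obtain local equilibrium goes back to Holley [Ho] and to Guo, Papanicolaou and Varadhan [GPV]. On a lattice one then works in fixed boxes, and the difficulty here is that a changing map has none. We replace them by pieces of the labelled map given by Miermont's bijection [Mi1]. Realising leaf moves by flips, and building canonical paths from uniformly growing trees, are ideas of [CS]. The concentration of local statistics used at the end has an analogue for triangulations in [B2].

Section 2 recalls the bijection and Section 3 defines the dynamics. The results are stated and proved in Section 4. The letters $C$ and $c$ denote positive universal constants, which may change from one occurrence to the next.

## 2 Preliminaries

### 2.1 Labelled trees

A *labelled map* is a finite planar map with integer labels $\ell(v)$ on its vertices, which differ by at most $1$ along each edge. There are $T_a=3^a\frac1{a+1}\binom{2a}{a}$ rooted labelled trees with $a$ edges and a given root label. Let $\mathbb T_a$ be the set of those in which no label is smaller than the root label. It is classical that $|\mathbb T_a|=2T_a/(a+2)$. Hence
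$$
12^a(a+1)^{-C}\le|\mathbb T_a|\le T_a\le12^a,\qquad T_{a+1}\le12\,T_a. \tag{1}
$$

**Lemma 1.** *There is a random sequence $(Y_a)_{a\ge0}$ such that $Y_a$ is a uniform labelled tree with $a$ edges, and $Y_{a+1}$ is obtained from $Y_a$ by adding a leaf.*

*Proof.* Łuczak and Winkler [LW] proved that uniform binary trees can be grown one node at a time. Under the correspondence "first child, next sibling" between binary trees and plane trees, adding a node adds a leaf. Give each new edge an independent uniform increment in $\{-1,0,1\}$. ∎

### 2.2 Quadrangulations

A *quadrangulation* is a map on the sphere whose faces have degree four. Multiple edges are allowed. It is bipartite, and it has $2n$ edges if it has $n$ faces. Let $\mathbf Q_n$ be the set of quadrangulations with $n$ faces rooted at an oriented edge, so that $|\mathbf Q_n|=|\mathbb T_n|$. We write $\pi$ for the law of a uniform element of $\mathbf Q_n$ whose root has been forgotten.

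The ball $B_r(o)$ is the submap formed by the edges with an endpoint at distance less than $r$ from the vertex $o$, and $|B_r(o)|$ is its number of edges. For a rooted map, $B_r$ is the rooted ball around the origin of the root.

**Theorem 1** ([Kr], see also [Me]). *For every $r$, the ball $B_r$ of a uniform element of $\mathbf Q_n$ converges in distribution to the ball $B_r$ of an infinite quadrangulation, the UIPQ. We denote the law of the UIPQ by $\nu$.*

### 2.3 Schaeffer's bijection with several sources

Let $\mathfrak m$ be a labelled map. The corners of each face are ordered cyclically along its contour. In each face, add a vertex called its *source*, whose label is one less than the minimal label of the face. The *successor* of a corner is the next corner of the same face with a smaller label, or the source if there is none. Draw an *arc* from each corner to its successor, without crossings. The arcs form a map $\Phi(\mathfrak m)$.

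**Theorem 2** ([Mi1]; [Sch] for $k=1$). *The construction $\Phi$ is a bijection between:*

- *labelled maps with $n$ edges and $k$ faces;*
- *quadrangulations with $n$ faces and $k$ distinct vertices $x_i$ carrying integer labels $d_i$, such that for $i\ne j$ we have $|d_i-d_j|<d(x_i,x_j)$ and $d_i-d_j+d(x_i,x_j)$ is even.*

*The labels are recovered by $\ell(v)=\min_i(d_i+d(v,x_i))$. Each face of $\Phi(\mathfrak m)$ contains exactly one edge of $\mathfrak m$.*

Distances are always measured in the quadrangulation. Corners of $\mathfrak m$ correspond to edges of $\Phi(\mathfrak m)$, and we carry marks from one side to the other in this way. Following successors shows that
$$
\ell(v)=d_i+d(v,x_i)\quad\text{if $v$ is incident to the face of $x_i$.} \tag{2}
$$
Note also that an arc can end at a corner only if the preceding corner has a larger label.

## 3 The flip dynamics

### 3.1 Finite quadrangulations

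If an edge separates two distinct faces, erasing it leaves a hexagon. To *flip* the edge is to replace it by one of the two other long diagonals of this hexagon. Any other edge is pendant and lies inside a digon. To flip it is to attach it to the other vertex of the digon. In the process $(Q_t)_{t\ge0}$, each edge is flipped at rate one, with a fair choice when there are two possibilities.

We use three permutations of $\mathbf Q_n$. The first, $\varphi$, flips the root edge clockwise, the edge carrying its orientation with it. The second reverses the root, and the third moves the root to the next edge around its origin. A *word* is a product of these permutations and their inverses. Since $\varphi$ is a permutation, $\pi$ is reversible for $(Q_t)$.

Throughout, $g$ is a real function of the unrooted quadrangulation. We also view it as a function on $\mathbf Q_n$, and $\|\cdot\|$ is the $L^2$ norm for the uniform probability on $\mathbf Q_n$. The Dirichlet form and the entropy are
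$$
\mathcal E(g)=n\|g\circ\varphi-g\|^2,\qquad \operatorname{Ent}(g^2)=\mathbb E_\pi\big[g^2\log(g^2/\|g\|^2)\big].
$$
By the triangle inequality, a word $w$ of length $|w|$ satisfies
$$
\|g\circ w-g\|^2\le|w|^2\,\mathcal E(g)/n. \tag{3}
$$

**Theorem 3** ([CS]). *The discrete-time flip chain on $\mathbf Q_n$ has spectral gap at least $cn^{-11/2}$. In particular, $\operatorname{Var}(g)\le Cn^{9/2}\mathcal E(g)$.*

We shall use the tensorisation of entropy over product measures. We shall also use two bounds for the uniform measure on a finite set $\mathcal X$ (see [DS] for the second):
$$
\operatorname{Ent}_{\mathcal X}(g^2)\le\log|\mathcal X|\;\mathbb E_{\mathcal X}[g^2],\qquad \operatorname{Ent}_{\mathcal X}(g^2)\le C\log|\mathcal X|\;\operatorname{Var}_{\mathcal X}(g). \tag{4}
$$

### 3.2 Infinite quadrangulations

Regard a rooted quadrangulation, finite or infinite, as a collection of squares glued along their sides. Give each edge a Poisson clock, which it keeps when it is flipped. The root follows its edge, so a uniformly rooted finite map stays uniformly rooted.

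During a time interval of length $1/4$, each clock rings with probability less than $1/3$. The dual graph has degree four, so the edges that ring form finite dual clusters, whose sizes are tight uniformly in the map. Performing the flips cluster by cluster, and iterating, defines $Q_t$ for all $t$. The same observation shows that the process is *local*: if the dual balls around the root converge in distribution along a sequence of initial maps, then they also converge at every fixed time.

## 4 Convergence to the uniform infinite quadrangulation

Let $H(t)$ be the relative entropy of the law of $Q_t$ with respect to $\pi$. If $A$ is a set of balls of radius $r$, let $F_A(q)$ be the proportion of oriented edges of $q$ whose ball $B_r$ belongs to $A$. Here is our main result.

**Theorem 4.** *For every $n\ge2$, every initial quadrangulation with $n$ faces and every $t\ge1$,*
$$
H(t)\le Cn\,t^{-c}.
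$$
*Moreover, for every $r\ge1$ and every set $A$ of balls of radius $r$,*
$$
\mathbb E\,\big|F_A(Q_t)-\nu(B_r\in A)\big|\le Cr\,\min(t,n)^{-c}.
$$

The linear time scale cannot be improved. Glue two large square grids along their boundaries. The resulting quadrangulation converges locally to $\mathbb Z^2$, and it still does so after $o(n)$ random flips.

**Corollary 1.** *Let $Q_0$ be a local limit in distribution of uniformly rooted random quadrangulations whose sizes tend to infinity, for instance $Q_0=\mathbb Z^2$. For $t\ge1$, the total variation distance between the balls of radius $r$ of $Q_t$ and of the UIPQ is at most $Crt^{-c}$. In particular, the UIPQ is the only such limit that is invariant under flips.*

These statements follow from a functional inequality.

**Theorem 5.** *For every $n$, every $R\ge1$ and every $g$ with $\|g\|=1$,*
$$
\operatorname{Ent}(g^2)\le CR^{C}\,\mathcal E(g)+CR^{-c}\,n .
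$$

*Remark.* Take $g$ proportional to an indicator function. If $0<\delta\le1$ and a set has $\pi$-measure at most $e^{-\delta n}$, then one random flip from a $\pi$-distributed element of the set leaves it with probability at least $c\delta^C$, whatever $n$ is.

Until the end of Section 4.4 we fix $g$ with $\|g\|=1$ and put $\mu=g^2\pi$. We first show that flips can resample any piece of a labelled map whose two ends have the same label. We deduce that, when $\mathcal E(g)/n$ is small, balls grow faster than linearly under $\mu$. This growth allows us to cover almost all of the map by such pieces.

### 4.1 Elementary moves and flips

An *insertion* in a labelled map $\mathfrak m$ adds a labelled vertex $v$, either as a leaf in a corner or in the middle of an edge, so that the result is a labelled map. That corner or edge is the *place* of the insertion. The insertion is *admissible* if it lowers the minimal label of no face, or if all the corners of $v$ lie in one face.

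An *elementary move* consists of a labelled map $\mathfrak m$ with $n-1$ edges and two insertions in it. Their places must be equal, or be a corner and an edge bordering that corner. If $\mathfrak m_1$ and $\mathfrak m_2$ are the two resulting maps, we write
$$
\Delta g=g(\Phi(\mathfrak m_2))-g(\Phi(\mathfrak m_1)).
$$
The move has *width at most $D$* if at most $D$ arcs end at each corner of the inserted vertex, in $\mathfrak m_1$ and in $\mathfrak m_2$, and at the corner of $\mathfrak m$ used as a place, if there is one.

Fix a large universal constant $C_0$. Let $\mathcal W_D$ be the set of products of at most $C_0$ words of the form $u^j$, where $|u|\le C_0$ and $j\le C_0D$. By (3),
$$
\sum_{w\in\mathcal W_D}\|g\circ w-g\|^2\le CD^C\,\mathcal E(g)/n. \tag{5}
$$

**Lemma 2.** *Consider an elementary move of width at most $D$ whose insertions are admissible. Root $\Phi(\mathfrak m_1)$ at an arc issued from the inserted vertex. Then some word of $\mathcal W_D$ sends it to a rooting of $\Phi(\mathfrak m_2)$.*

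*Proof.* Put $q=\Phi(\mathfrak m)$. An *extension of $q$ at a face* adds a vertex in that face and joins it to two opposite corners. An *extension at an edge* doubles that edge and puts a pendant edge in the digon. The two extensions at an edge differ by one flip. An extension at a face is one flip away from an extension at any prescribed side of the face. The extra vertex can therefore follow any path of the dual graph. If the path turns around one vertex, this is done by repeating a fixed word.

Let $\gamma$ be a corner of $\mathfrak m$. The arc issued from $\gamma$ borders the face of $q$ containing the edge of $\mathfrak m$ after $\gamma$. It is separated from the face containing the edge before $\gamma$ only by the arcs ending at $\gamma$. So it suffices to transform $\Phi(\mathfrak m_i)$, by a word of the required form, into an extension of $q$. This extension must be at the arc of the place if the place is a corner, and at the face containing the place if it is an edge. Let $v$ be the inserted vertex and $l$ its label.

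*First case: no neighbour of $v$ in $\mathfrak m_i$ has a label larger than $l$.* No arc ends at $v$. The arcs not issued from $v$ are those of $q$, with one arc doubled if $v$ is a leaf. Thus $\Phi(\mathfrak m_i)$ is already the desired extension.

In the remaining cases, the neighbours of $v$ have labels in $\{l,l+1\}$.

*Second case: no minimal label is lowered.* Let $\gamma$ be a corner of $v$ that receives arcs, from the corners $\alpha_1,\dots,\alpha_j$ in contour order. Let $\gamma'$ be the next corner with label $l$. Then $\gamma'\ne\gamma$, and both have the same successor. The face just under the arc issued from $\gamma$ has $\gamma$ and $\gamma'$ as opposite corners.

Flip the arc issued from $\gamma$ into an arc $\alpha_1\to\gamma'$. Then flip $\alpha_1\to\gamma$ into $\alpha_2\to\gamma'$, and continue until $\alpha_{j-1}\to\gamma$ is flipped into $\alpha_j\to\gamma'$. None of the flipped edges is pendant, and each turns by one step in its hexagon, always in the same direction. Each flipped edge after the first is next to the edge just created, always on the same side. So these flips repeat a fixed word. Afterwards every $\alpha_i$ is joined to $\gamma'$, and $\gamma$ keeps a single arc.

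Now treat the other corner of $v$, if there is one. If $\gamma'$ is itself a corner of $v$ for one of the two corners $\gamma$, we begin with that one. This cannot happen for both, since no minimal label is lowered. In the end $v$ has one arc per corner, and every other corner is joined to its successor computed without $v$. This is the desired extension, and at most $3D$ flips were used.

*Third case: $v$ lowers the minimal label of its only face.* All other labels in that face are at least $l+1$. The source is joined only to $v$, once per corner of $v$, and every corner with label $l+1$ is joined to $v$. Raise the label of $v$ to $l+1$. The new source then receives the arcs that $v$ had, in the same cyclic order, and $v$ is joined only to the source. So the quadrangulation is unchanged, with the roles of $v$ and the source exchanged. We are back in the first case. ∎

### 4.2 Resampling a piece

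**Definition.** A *one-sided piece* is a rooted labelled tree, grafted in a corner of a labelled map. A *two-sided piece* is a path $v_0,\dots,v_\sigma$, with $\sigma\ge0$ and $\ell(v_0)=\ell(v_\sigma)$, together with a labelled tree grafted on each side of each $v_i$. It is substituted for a vertex of degree two of a labelled map, whose two edges are called *flanking*. The path is the *spine*. In both cases, the surrounding map with its distinguished site is the *frame*, and the label of the site is the *base label*.

The *size* of a piece is its number of edges. There are at most $(2a+1)T_a$ pieces of size $a$ of either kind, with a given base label. We view $\mathbb T_a$ as a set of pieces: in the two-sided case the spine is a point and the tree is on the left. A piece is *one-signed* if the labels of its spine are all at least the base label, or all at most the base label. One-sided pieces are one-signed by convention.

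Fix a frame with $n-a$ edges, where $a\ge1$. For a piece $\theta$ of size $a$, write $g(\theta)$ for the value of $g$ on the quadrangulation obtained by filling the frame with $\theta$ and applying $\Phi$.

**Proposition 1.** *Let $\mathcal X$ be a set of one-signed pieces of size $a$, and let $Y$ be uniform in $\mathbb T_a$. There is a family $\Gamma$ of elementary moves such that*
$$
\sum_{\theta\in\mathcal X}\mathbb E\big[(g(\theta)-g(Y))^2\big]\le Ca^C\sum_\Gamma(\Delta g)^2. \tag{6}
$$
*Each move of $\Gamma$ is indexed by a piece $\zeta$ of size $a-1$ filling the frame, and by two insertions. Their places are corners of $\zeta$, edges of $\zeta$, or flanking edges.*

*Moreover, consider a constant lower bound on the labels of one side, or on the labels of the spine. If it holds throughout $\mathcal X$, then it holds for these pieces $\zeta$ and for the inserted vertices.*

*Proof.* We build a random path from each $\theta\in\mathcal X$ to $Y$. A *step* erases a vertex of degree one or two, leaving a piece $\zeta$ of size $a-1$, and inserts a vertex elsewhere. It is carried out by at most $Ca$ elementary moves, which transport the vertex through adjacent places. At each intermediate place, the vertex takes the largest label of its neighbours.

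Let $(Y_m)_{m\le a}$ be the sequence of Lemma 1, conditioned on $Y_a\in\mathbb T_a$, and set $Y=Y_a$. We keep a *store* at the beginning of the left side of the piece. Whenever the rest of the piece has $a-m$ edges, the store is $Y_m$. It remains to describe how the rest is reduced to a point.

To erase or to regrow one of the grafted trees of $\theta$, we use an independent copy of the sequence of Lemma 1, conditioned to end at that tree. This settles the one-sided case.

In the two-sided case, let $v_k$ be a vertex of the spine whose label is farthest from the base label. Consider the pairs $(i,j)$ with $0\le i\le k\le j\le\sigma$ and $\ell(v_i)=\ell(v_j)$. There is a simple path of such pairs from $(k,k)$ to $(0,\sigma)$ along which each coordinate changes by at most $1$ at a time. This is the mountain climbing lemma [Wh], and here is a proof. The function $\ell(v_i)-\ell(v_j)$ has one weak sign on the sides $i=k$ and $j=\sigma$ of the rectangle, and the opposite weak sign on the two other sides. It therefore vanishes on every nearest-neighbour path joining these two parts of the boundary. Planar duality gives the required path.

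The *state* $(i,j)$ is obtained from $\theta$ by deleting the spine between $v_i$ and $v_j$, deleting the trees grafted on $v_i,\dots,v_j$, and identifying $v_i$ with $v_j$. We reach the state $(k,k)$ by erasing the two trees of $v_k$. We pass from a state $(i,j)$ to the next state $(i',j')$ in three stages.

1. Erase the trees of the vertices $v_s$ with $s\in[i',j']\setminus[i,j]$.
2. Adjust the spine. If $(i',j')=(i-1,j+1)$, erase the identified vertex and then $v_{j+1}$. If only one index moves outwards, the corresponding edge has equal end labels, and we erase its second endpoint. Inward moves are the reverse operations. If both indices move in the same direction, the labelled spine is already correct.
3. Regrow the trees of the vertices $v_s$ with $s\in[i,j]\setminus[i',j']$.

The spine vertices that we erase carry no tree, and the first vertex of the spine, which carries the store, is never erased. The rest of the piece never has more than $a$ edges. The path ends at $Y$ after at most $Ca^3$ steps. Each label used on a given side is either a label of $\theta$ on that side, or at least the base label. The labels used on the spine are labels of the spine of $\theta$. This proves the assertions about places and labels.

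We now bound the congestion. A moment of the construction is specified by boundedly many integers of size $O(a)$. These are $\sigma,i,j,i',j'$, the stage, the size $m$ of the store, the tree being processed, its full size $b$ and its current size $b'$. Fix these integers and the current piece. They determine the store and the partial tree. They also determine all of $\theta$, except for the tree being processed and boundedly many pieces of total size at most $m-(b-b')+2$. We have three estimates.

- There are at most $Ca^C12^{\,m-(b-b')}$ choices for those missing pieces.
- The probability of seeing the given partial tree, summed over all trees of size $b$, is $T_b/T_{b'}\le12^{\,b-b'}$.
- The probability of seeing the given store is at most $T_a/(|\mathbb T_a|\,T_m)\le Ca^C12^{-m}$.

Multiplying, we find that the expected number of visits to a given piece, summed over $\theta\in\mathcal X$, is at most $Ca^C$. A given elementary move can occur in steps starting from at most $Ca$ pieces, so the same bound holds for its expected number of uses. The Cauchy–Schwarz inequality along the paths gives (6). ∎

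### 4.3 Growth of balls

In this section and the next, $R=400^j$ for an integer $j\ge1$, and $R^2\le n$. Put $\kappa=1/200$. A vertex $o$ is *thin* if $|B_{4R}(o)|<R^{1+\kappa}$, and an edge is thin if one of its endpoints is. Our aim is to show that thin edges are rare when $\mathcal E(g)/n$ is small.

Let $L$ be a multiple of $8$. A *tube of scale $L$* is a triple $(x,y,z)$ of vertices such that:

- $d(x,y)=d(x,z)=L$ and $d(y,z)=2L$;
- every vertex at distance $L$ from $x$ is at distance less than $L$ from $y$ or from $z$;
- $|B_{4L}(x)|\le L^3$.

The next lemma is deterministic. It is an instance of the principle that a connected set which is nowhere close to a line has dimension larger than one (compare [BJ]).

**Lemma 3.** *If $o$ is thin, there is a tube $(x,y,z)$ of some scale $L\in[\sqrt R,R]$ with $d(o,x)<2R$.*

*Proof.* Suppose that there is none. Let $P$ be a geodesic path of length $s$, all of whose vertices are within distance $2R-s$ of $o$. Let $h$ be a $1$-Lipschitz function on the vertices that increases from $h_0$ to $h_0+s$ along $P$. Put
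$$
U(P,h)=\{w:\ d(w,P)\le s,\ \ h_0\le h(w)<h_0+s\}.
$$
We prove by induction on $i\le j$ that $|U(P,h)|\ge21^i\sqrt R$ when $s=20^i\sqrt R$. This is clear for $i=0$.

For $i\ge1$, cut $P$ into $20$ paths of length $s'=s/20$. Their sets $U(\cdot,h)$ are disjoint subsets of $U(P,h)$. We shall find one more.

Let $x$ be the midpoint of $P$, let $L=8s'$, and let $y,z$ be the vertices of $P$ at distance $L$ from $x$. We have $B_{4L}(x)\subset B_{4R}(o)$, so this ball has at most $L^3$ edges. Since $(x,y,z)$ is not a tube, some vertex $w$ at distance $L$ from $x$ is at distance at least $L$ from $y$ and from $z$. If $p\in P$ and $u=|d(p,x)-L|$, the triangle inequality gives $d(w,p)\ge\max(u,L-u)$. Hence $d(w,P)\ge4s'$.

Let $P'$ consist of the last $s'$ steps of a geodesic from $x$ to $w$. The set $U(P',d(x,\cdot))$ lies within distance $9s'$ of $x$, so it is contained in $U(P,h)$. It lies at distance at least $2s'$ from $P$, so it misses the twenty previous sets. The induction hypothesis applies to all $21$ paths, and the induction is complete.

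Since $R^{1+\kappa}\le n$, the ball $B_{4R}(o)$ is not the whole map, so a geodesic of length $R$ starts from $o$. We obtain at least $420^j$ vertices within distance $2R$ of $o$. As $420^j-1\ge R^{1+\kappa}$, this contradicts the thinness of $o$. ∎

**Lemma 4.** *The expected number of tubes of scale $L$ under $\mu$ is at most*
$$
CL^C\big(\mathcal E(g)+n\,e^{-cL^{1/4}}\big).
$$

*Proof.* *Finding a deep piece.* Apply Theorem 2 to a tube, with sources $x,y,z$ of label $0$. Let $\mathfrak m$ be the labelled map and $F$ the face of $x$. All labels of $F$ are smaller than $L$. Otherwise, following successors would give a vertex of $F$ with label $L$, which the definition of a tube forbids. Hence $F$ has at most $L^3$ corners. By (2), a vertex incident to two different faces has label at least $L/2$.

Delete leaves of $\mathfrak m$ repeatedly, and call what remains the core. Choose a corner of $F$ with label $1$. It belongs to a tree, possibly trivial, grafted in a corner of the core at a vertex $w$.

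If $\ell(w)>L/4$, we take this tree as a one-sided piece.

If $\ell(w)\le L/4$, then $w$ is incident only to $F$, so its edges in the core are bridges. A planar map with three faces, no leaf and a bridge consists of two disjoint cycles joined by a path. The ends of this path have labels at least $L/2$, and $w$ is an interior vertex of it. Follow the path from $w$ in both directions until the label first equals $L/2-1$. This subpath, with its trees, is a one-signed two-sided piece.

In both cases the piece and its flanking edges border only $F$. The piece has size $a\le L^3$, and it is *deep*, meaning that one of its labels is at least $L/8$ below the base label.

Deep pieces are rare. By the maximal form of Hoeffding's inequality, at most $4^ae^{-\sqrt L/4}$ plane trees with $a$ edges have height larger than $L^{7/4}$. In any other tree, uniform label increments produce a deviation of $L/8$ with probability at most $2ae^{-cL^{1/4}}$. By (1), the number of deep pieces of size $a$ is at most $\eta\,|\mathbb T_a|$, where $\eta=CL^Ce^{-cL^{1/4}}$.

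Choose one such piece for each isomorphism class of quadrangulations with a tube, and group these classes by their frame. The frame remembers which face belongs to which source. Each frame comes with a set $\mathcal X$ of deep pieces, and Proposition 1 gives
$$
\sum_{\theta\in\mathcal X}g(\theta)^2\le2\eta\sum_{\theta\in\mathbb T_a}g(\theta)^2+CL^C\sum_\Gamma(\Delta g)^2. \tag{7}
$$
All insertions take place inside $F$, so they are admissible, and the moves have width at most $L^3$.

*Summing over frames.* Consider a labelled map $\mathfrak m'$ occurring on the right-hand side of (7) for some frame, together with a corner of its face $F$. Root $q'=\Phi(\mathfrak m')$ at the arc of this corner. We claim that each element of $\mathbf Q_n$ arises from at most $CL^C$ such pairs.

Let $(q,x,y,z)$ be a tube with the same frame. The arcs outside $F$ are the same in $q$ and $q'$, and $F$ still has at most $L^3$ arcs. The new source $x'$ of $F$ has its label in $[0,L]$. Call a vertex an *exit* if it is incident to $F$ and to another face. Exits belong to the frame and have labels smaller than $L$. A geodesic of $q$ from $y$ to $x$ uses no arc of $F$ before it meets an exit. By (2), $y$ is therefore within distance $2L$ of $x'$ in $q'$, and so is $z$.

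Let $u$ be the origin of the root. The three sources lie in the ball of $q'$ of radius $\ell(u)+2L$ around $u$. Every exit is at distance at least $\ell(u)-L$ from $u$. So an edge of this ball is either an arc of $F$, or is reached from an exit by at most $3L$ arcs outside $F$. In the second case it belongs to the ball $B_{4L}(x)$ of $q$. The ball around $u$ thus has at most $2L^3$ edges.

It follows that the sources lie in the largest ball around $u$ having at most $2L^3$ edges. This leaves at most $CL^{10}$ choices for the sources and the label of $x'$. These choices determine $\mathfrak m'$ by Theorem 2, which proves the claim.

Given $\mathfrak m'$ and a corner of an inserted vertex, there are boundedly many elementary moves. There are at most $CL^C$ possible frames, since a frame is specified by boundedly many positions on the contour of $F$. By the claim, Lemma 2 and (5), the sum of (7) over all frames is at most
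$$
CL^C\,|\mathbf Q_n|\,\big(\eta+\mathcal E(g)/n\big).
$$
Finally, $\pi(q)=4n/(|\operatorname{Aut}q|\,|\mathbf Q_n|)$. Hence the expected number of tubes is at most $4n/|\mathbf Q_n|$ times this sum. ∎

**Proposition 2.** *The expected number of thin edges under $\mu$ is at most $CR^C\mathcal E(g)+Cn/R$.*

*Proof.* Lemma 3 assigns a tube to each thin vertex. The thin vertices assigned to one tube are at distance less than $4R$ from one another, so together they have fewer than $R^{1+\kappa}$ incident edges. Sum the bound of Lemma 4 over $L\in[\sqrt R,R]$. ∎

### 4.4 The entropy inequality

We now prove Theorem 5. Changing the constants, we may round $R$ up to a number $400^j$ with $j\ge1$. If $R^2>n$, the inequality follows from Theorem 3 and (4). We therefore assume that $R^2\le n$, and put
$$
M=R^{1+\kappa/2},\qquad k=\lceil n/M\rceil .
$$

**Step 1: sources and blocks.** Let $\Omega$ be the set of triples $(q,S,S')$, where $q\in\mathbf Q_n$, the sets $S$ and $S'$ each consist of $k$ edges, and $S$ contains the root edge. Let $\mathbb P$ be the uniform probability on $\Omega$. We still write $\mu$ for $g^2\mathbb P$. Colour the vertices properly in black and white, with the origin of the root black. Under $\mu$, given the unrooted coloured quadrangulation, $S$ and $S'$ are independent and uniform.

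Take as sources the black endpoints of the edges of $S$, with label $0$. Theorem 2 identifies $\Omega$ with the set of labelled maps with $n$ edges and positive labels, equipped with two sets $S,S'$ of $k$ corners. The corners of $S$ have label $1$, each face contains at least one of them, and one of them is the root.

Cut the contour of each face just before each corner of $S\cup S'$. This gives at most $2k$ *blocks*. The *bottom* of a block is its first corner of minimal label. A corner is *special* if it is a bottom or belongs to $S\cup S'$. An edge is special if it borders a special corner.

**Step 2: the frozen map.** Delete repeatedly the leaves whose edge is not special, and call what remains the *skeleton*. Its *nodes* are the endpoints of special edges and the vertices whose degree in the skeleton is not two. The skeleton has at most $k$ faces and $O(k)$ leaves. By Euler's formula, the nodes cut it into $O(k)$ paths, which we call *branches*.

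*Freeze* the first and the last edge of each branch. Along the rest of the branch, also freeze the *ladder edges*. These are the edges which, when this remaining path is read from one of its ends, lead to a label smaller than all those read so far. Between consecutive frozen edges of a branch lies a path, possibly a single vertex, with equal end labels and no smaller label. With its grafted trees, it forms a two-sided piece. In each non-special corner of the skeleton at a node, the grafted tree, possibly trivial, is a one-sided piece.

Reducing every piece to a point gives the *frozen map*, which keeps its labels, its marks and its bottoms. Let $N$ be its number of edges. There are at most $2N$ pieces, and their sizes $a_i$ add up to $n-N$.

Two elements of $\Omega$ are in the same *class* if they have the same frozen map and the same sizes $a_i$. Each side of a piece lies in a single block. A class is described exactly by the following conditions on each piece:

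- it has the prescribed size, and no label of its spine is below the base label;
- on each side, its labels are at least the label of the bottom of the block, and strictly larger if that side comes before the bottom.

These conditions are necessary. They are also sufficient, since pieces satisfying them give back the same bottoms, the same nodes and the same ladder edges. A class is therefore a product $\prod_i\mathcal X_i$, and each factor $\mathcal X_i$ contains $\mathbb T_{a_i}$.

A *fibre* is a subset of a class obtained by letting one piece vary and fixing the others. Let $\mathcal K(\omega)$ be the class of $\omega\in\Omega$. The chain rule and the tensorisation of entropy give
$$
\operatorname{Ent}(g^2)\le\mathbb E_\mu\big[-\log\mathbb P(\mathcal K(\omega))\big]+\sum_{\text{fibres }\mathcal X}\mathbb P(\mathcal X)\operatorname{Ent}_{\mathcal X}(g^2). \tag{8}
$$

**Step 3: the classes are large.** We have $|\Omega|\le12^n(2en/k)^{2k}$. By (1) and the concavity of the logarithm,
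$$
-\log\mathbb P(\mathcal K)\le N\log12+2k\log\frac{2en}k+CN\log\Big(1+\frac n{2N}\Big)\le C\sqrt{(N+k)\,n}.
$$

A branch has at most two ladder edges between two given consecutive labels. Hence $N$ is at most $CkR$ plus the number of corners with label larger than $5R$. If the arc of such a corner has an endpoint $o$, then $B_{4R}(o)$ contains no edge of $S$. For an edge that is not thin, this has conditional probability at most
$$
\exp\big(-R^{1+\kappa}k/2n\big)\le\exp\big(-R^{\kappa/2}/2\big).
$$
Together with Proposition 2, this gives
$$
\mathbb E_\mu[N+k]\le CnR^{-\kappa/2}+CR^C\mathcal E(g).
$$
Since $\sqrt{(N+k)n}\le R^{\kappa/4}(N+k)+R^{-\kappa/4}n$, the first term of (8) is at most
$$
CnR^{-\kappa/4}+CR^C\mathcal E(g). \tag{9}
$$

**Step 4: heavy fibres.** A block is *heavy* if it has more than $M^2$ corners, or if more than $M^6$ arcs end in it. A piece is heavy if one of its sides lies in a heavy block. A fibre is heavy if its varying piece is heavy in every configuration of the fibre.

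Let $X$ be the number of corners in heavy blocks. Because of the marks $S'$, a given corner lies in a block with more than $M^2$ corners with probability at most $Ce^{-cM}$. At most $2n/M^6$ blocks receive more than $M^6$ arcs. Therefore
$$
\mathbb E_\mu[X]\le Cne^{-cM}+2nM^{-4}.
$$
There are at most $X$ heavy pieces, and each has at most $M^2$ corners outside heavy blocks. Their total size is thus at most $(1+M^2)X$. A fibre whose piece has size $a$ satisfies $\log|\mathcal X|\le Ca$. By the first bound in (4), the heavy fibres contribute to (8) at most
$$
C(1+M^2)\,\mathbb E_\mu[X]\le CnM^{-2}. \tag{10}
$$

**Step 5: the other fibres.** Let $\mathcal X$ be a fibre that is not heavy and whose piece has size $a\ge1$. Then $a\le M^2$. Let $J$ and $J'$ be the blocks containing the sides of the piece, which may coincide. The variance of $g$ on $\mathcal X$ is at most the average of $(g(\theta)-\mathbb E\,g(Y))^2$. By (4) and Proposition 1,
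$$
\mathbb P(\mathcal X)\operatorname{Ent}_{\mathcal X}(g^2)\le\frac{CM^C}{|\Omega|}\sum_{\Gamma(\mathcal X)}(\Delta g)^2. \tag{11}
$$

These moves respect the lower bounds of Step 2. So they are admissible, they join elements of $\Omega$, and they preserve the minimal label of every block. For a corner outside $J\cup J'$, the block containing its successor depends only on these minima and on the labels outside $J\cup J'$. It is therefore the same throughout the moves. Comparing with a configuration of $\mathcal X$ in which the piece is not heavy, we see that all the moves have width at most $D=4M^6$.

A given move, with its marks, belongs to $\Gamma(\mathcal X)$ for at most two fibres. Indeed, apply Step 2 to its underlying map with $n-1$ edges. This recovers the frozen map and all the pieces, one of which has lost an edge. That piece contains the place of the move or is flanked by it.

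Finally, a move is determined up to boundedly many choices by an element of $\Omega$ and an arc issued from the inserted vertex. By Lemma 2 and (5), the sum of (11) over the fibres is at most
$$
CM^C\,n\sum_{w\in\mathcal W_D}\|g\circ w-g\|^2\le CR^C\mathcal E(g). \tag{12}
$$
Inserting (9), (10) and (12) in (8) proves Theorem 5. ∎

### 4.5 Proof of the main result

We need a last lemma, which passes from entropy to balls. The locality of Schaeffer's bijection used in its proof is the argument of Curien, Ménard and Miermont [CMM].

**Lemma 5.** *Let $\mu$ have relative entropy $H$ with respect to $\pi$, with $n\ge2$. For every set $A$ of balls of radius $r$,*
$$
\mathbb E_\mu\big|F_A-\nu(B_r\in A)\big|\le Cr\Big(\frac{H+\log n}n\Big)^{1/14}.
$$

*Proof.* Code a rooted labelled tree with $n$ edges by the $2n$ steps of its contour, each up-step carrying its label increment. Let $\mathbf P$ be the law of independent steps, with probability $1/2$ for a down-step and $1/6$ for each of the three up-steps. Under $\mathbf P$, the sequence codes a tree with probability $T_n12^{-n}\ge cn^{-3/2}$, and this tree is then uniform. Its image under $\Phi$ has law $\pi$, because all quadrangulations with $n$ faces have $n+2$ vertices. Hence $\mu$ lifts to a law on sequences whose relative entropy with respect to $\mathbf P$ is at most $H+C\log n$.

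Fix an integer $L\ge1$. Consider the corner visited at time $i$, at a vertex $u$. Call $i$ *certified* if $u$ has an ancestor $w$ with label $\ell(u)-r-2$, and the excursion of the contour above $w$ that contains $i$ lies within $[i-L,i+L]$. This depends only on the steps in that window.

Suppose that $i$ is certified. An arc cannot pass over a corner whose label is smaller than the label of its origin. So, for a vertex of the excursion with label larger than $\ell(w)$, all incident arcs stay within the excursion. By induction on the distance, every vertex within distance $r+1$ of $u$ is such a vertex. The window therefore determines the ball $B_r$ around the arc of time $i$, for both orientations of that arc.

Under $\mathbf P$, the labels of the successive ancestors form a lazy simple random walk. It fails to descend by $r+2$ within $K$ generations with probability at most $Cr/\sqrt K$. The contour fails to descend by $K$ on one of the two sides of the window with probability at most $CK/\sqrt L$. Taking $K=\lceil L^{1/3}\rceil$, a time is uncertified with probability at most $CrL^{-1/6}$.

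Let $\chi_i$ indicate that $i$ is not certified. Let $\psi_i$ be $0$ in that case, and otherwise the proportion of the two orientations whose ball lies in $A$. Let $\chi$ and $\psi$ be the sums of these variables over $L\le i\le2n-L$, divided by $2n$. Then
$$
|F_A-\psi|\le\chi+CL/n .
$$
Changing one step changes $\chi$ and $\psi$ by at most $CL/n$. By the bounded differences inequality, both are sub-Gaussian under $\mathbf P$, with variance proxy $CL^2/n$. The variational formula for relative entropy then gives
$$
\mathbb E_\mu|F_A-p_L|\le CrL^{-1/6}+CL\sqrt{(H+\log n)/n}, \tag{13}
$$
where $p_L$, the $\mathbf P$-mean of $\psi_i$, does not depend on $n$.

Apply (13) with $\mu=\pi$ and let $n\to\infty$. By Theorem 1, $|p_L-\nu(B_r\in A)|\le CrL^{-1/6}$. We may assume that $H+\log n\le n$, and we conclude by taking $L=\lceil(n/(H+\log n))^{3/7}\rceil$. ∎

*Proof of Theorem 4.* Let $f_s$ be the density of $Q_s$ with respect to $\pi$. For a reversible chain, $H'(s)\le-4\mathcal E(\sqrt{f_s})$ (see [DS]). Also $H(0)\le\log|\mathbf Q_n|\le n\log12$. So there is a time $s\le t$ with $\mathcal E(\sqrt{f_s})\le n/t$. By Theorem 5,
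$$
H(t)\le H(s)\le Cn\big(R^C/t+R^{-c}\big).
$$
Choosing for $R$ a small power of $t$ gives the first assertion. The second follows from Lemma 5. ∎

*Proof of Corollary 1.* Take the faces incident to the vertices within distance $r$ of the origin of the root, and glue them along the edges incident to these vertices. Call the result $\widetilde B_r$. It determines $B_r$, and it is determined by $B_{r+3}$. For a given finite $b$, the event $\{\widetilde B_r=b\}$ depends only on a dual ball of bounded radius.

Run the dynamics on the finite maps approximating $Q_0$. By locality, the probability of $\{\widetilde B_r=b\}$ at time $t$ converges to the corresponding probability for $Q_t$. Theorem 4 and Fatou's lemma give
$$
\sum_b\Big(\nu(\widetilde B_r=b)-\mathbb P\big(\widetilde B_r(Q_t)=b\big)\Big)^+\le Cr\,t^{-c}.
$$
The left-hand side is the total variation distance between the two laws of $\widetilde B_r$. This proves the estimate, and shows that an invariant limit must be the UIPQ. The UIPQ is itself invariant, by locality, Theorem 1 and the invariance of $\pi$. ∎
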